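\documentclass[a4paper,oneside,11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{theointro}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem*{defintro}{Definition}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ia}{\mathrm{IA}_N(\mathbb{Z}/3\mathbb{Z})}
\newcommand{\ens}{\mathrm{FS}^{ens}}
\newcommand{\NS}{\mathrm{FS}^{ns}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\Pstab}{(P_{\mathrm{stab}})}

\title{Commensurations of normal subgroups of $\Out(F_N)$}
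\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $N\ge 3$. We prove that a normal subgroup of $\Out(F_N)$ has abstract commensurator $\Out(F_N)$ as soon as it contains one element of infinite order that preserves two conjugacy classes of corank one free factors, for instance an element supported on a free factor of corank two. This is an analogue of a theorem of Brendle and Margalit on mapping class groups, and it applies to groups that are not twist-rich in the sense of Horbez--Wade or Hensel--Horbez--Wade. The number two is optimal in every rank: if a Dehn twist preserves only one such conjugacy class, then the normal closure of any large power of it is a free product with uncountable abstract commensurator.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The \emph{abstract commensurator} $\Comm(\Gamma)$ of a group $\Gamma$ consists of the isomorphisms between finite-index subgroups of $\Gamma$, two of them being identified if they agree on a subgroup of finite index. When $\Gamma$ is normal in a group $G$, conjugation defines a map $G\to\Comm(\Gamma)$, and one may ask whether $\Gamma$ remembers $G$, in the sense that this map is an isomorphism.

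For the extended mapping class group of a closed surface, Brendle and Margalit \cite{BM} showed that it suffices for $\Gamma$ to contain a single nontrivial element of small enough support. Some condition is needed: there are free normal subgroups \cite{DGO}, and Clay, Mangahas and Margalit \cite{CMM} found other normal subgroups that are free products.

For $\Out(F_N)$, the known results ask for much more than one element. Farb and Handel \cite{FH} treated $\Gamma=\Out(F_N)$ with $N\ge 4$. Horbez and Wade \cite{HW} computed $\Comm(\Gamma)$ when $N\ge 4$ and $\Gamma$ is \emph{twist-rich}, a class that includes the terms of the Andreadakis--Johnson filtration. In rank $3$ they treated the Torelli group $\IA_3$ and the subgroups containing a power of every Dehn twist. Hensel, Horbez and Wade \cite{HHW} then relaxed the definition of twist-richness and classified all embeddings of such groups into $\Out(F_N)$; in rank $3$ they require a power of every Nielsen automorphism. Under either definition, a twist-rich group contains automorphisms $x_N\mapsto zx_N$ with $z$ a nontrivial element of the \emph{rank two} free factor $\langle x_1,x_2\rangle$. This yields direct products of $2N-4$ nonabelian free groups, on which both papers rely. We show that for normal subgroups, \emph{corank two} is enough.

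\begin{defintro}
An element of $\Out(F_N)$ is \emph{small} if it has infinite order and preserves two distinct conjugacy classes of free factors of rank $N-1$.
\end{defintro}

\begin{theointro}\label{theo:main}
Let $N\ge 3$, and let $\Gamma$ be a normal subgroup of $\Out(F_N)$ that contains a small element. Then the natural maps $\Out(F_N)\to\Aut(\Gamma)$ and $\Out(F_N)\to\Comm(\Gamma)$ are isomorphisms.

More precisely, if $\Gamma'$ is any normal subgroup of $\Out(F_N)$, then every isomorphism from a finite-index subgroup of $\Gamma$ onto a finite-index subgroup of $\Gamma'$ is the conjugation by a unique element of $\Out(F_N)$. In particular $\Gamma$ is not isomorphic to any other normal subgroup of $\Out(F_N)$.
\end{theointro}

\noindent\emph{Examples.} An element of infinite order is small if it is \emph{supported on a free factor of corank two}, that is, if for some basis it has a representative that preserves $\langle x_1,\dots,x_{N-2}\rangle$ and fixes $x_{N-1}$ and $x_N$. So is $x_N\mapsto zx_N$ for any nontrivial $z\in\langle x_1,\dots,x_{N-2}\rangle$, and so is every nontrivial power of $x_N\mapsto x_1x_Nx_1^{-1}$. Theorem~\ref{theo:main} therefore recovers the abstract commensurators of all the normal subgroups covered by \cite{FH,HW,HHW}. In Section~\ref{sec:examples} we prove that for $N=3$ and for every $N\ge 5$, it applies to normal subgroups that none of these papers covers. (For $N=4$, corank two is rank two, and Lemma~\ref{lemma:small} below shows that our hypothesis amounts to twist-richness in the sense of \cite{HHW}.)

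\medskip

It is natural to hope that a single invariant corank one free factor would do, or at least that every normal subgroup containing a Dehn twist is rigid. Our second theorem shows that this fails, and that among Dehn twists smallness is exactly the right condition. Here a \emph{Dehn twist} is a nontrivial twist about a half-edge of a one-edge free splitting (see Section~\ref{sec:twists}). An element of a free group is \emph{simple} if it lies in a proper free factor.

\begin{theointro}\label{theo:sharp}
Let $N\ge 3$, and let $D\in\Out(F_N)$ be a Dehn twist. Exactly one of the following holds.
\begin{enumerate}
\item The twist $D$ is small, and the normal closure of every nontrivial power of $D$ has abstract commensurator $\Out(F_N)$.
\item For some decomposition $F_N=A\ast\langle t\rangle$ and some nonsimple element $z$ of $A$, the twist $D$ is the identity on $A$ and sends $t$ to $zt$ or to $ztz^{-1}$. For all large $n$, the normal closure of $D^n$ is a nontrivial free product, and its abstract commensurator is uncountable.
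\end{enumerate}
\end{theointro}

For $t\mapsto zt$, the factors of the free product are copies of $F_\infty\times F_\infty$. The twist $t\mapsto ztz^{-1}$ is supported on $A$, so the bound on supports in Theorem~\ref{theo:main} cannot be improved from corank two to corank one.

Let us say what is not proved here. Normality is essential to our argument, so we do not recover the statements of \cite{HW,HHW} about non-normal subgroups or arbitrary embeddings. We also do not claim that every rigid normal subgroup contains a small element. In particular, the terms of the Andreadakis--Johnson filtration of $\Out(F_3)$ after $\IA_3$ contain none, and we do not determine their commensurators.

\paragraph*{Strategy of proof.} The outline for Theorem~\ref{theo:main} is that of \cite{HW}. We show that an isomorphism permutes the stabilizers of nonseparating free splittings, and that it induces an automorphism of a graph which is known to be rigid. From \cite{HW} we also take the idea, credited there to Bridson, of recognizing these stabilizers from the normal subgroup $K_1\times K_2$ formed by left and right twists, as well as the structure of stabilizers of arational trees, due to Guirardel and Levitt.

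The difficulty is that our groups need not contain any twist with a twistor in a factor of rank less than $N-2$. We can therefore neither count direct factors nor assume that centralizers contain twists. Instead we create twists, as commutators of elements of $\Gamma$ with twists of $\Out(F_N)$. If a subgroup that looks like a stabilizer preserves no free splitting, then it preserves a splitting with a vertex group on which $K_1$, say, acts trivially. We show that a direct product of three free groups acts on this vertex group, and that one of its factors virtually fixes a splitting from which commutators produce a copy of $\Z^2$ centralizing a normal subgroup of $K_1$. This is impossible, as such centralizers are free.

Theorem~\ref{theo:sharp} is an application of the spinning families of \cite{CMM}, with projections given by angles in the free splitting graph. To bound angles from below we use a twisting number in the spirit of Clay and Pettet \cite{CP}, and classical small cancellation for the whole $\Aut(A)$-orbit of $z^n$.

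\paragraph*{Organization of the paper.} Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:normal} finds twists in normal subgroups and gives the examples. Section~\ref{sec:products} is about direct products of three free groups. Vertices and edges of the rigid graph are characterized in Sections~\ref{sec:vertices} and~\ref{sec:edges}. Section~\ref{sec:angles} contains the estimates on angles, and both theorems are proved in Section~\ref{sec:conclusion}.

\section{Background on $\Out(F_N)$}\label{sec:background}

\emph{In this section we fix notation and state the results on splittings, twists and arational trees that we need. Numbered references to \cite{HW} are to its arXiv version. We assume throughout that $N\ge 3$.}

\subsection{Free splittings}

A \emph{splitting} is a minimal action on a simplicial tree, and it is \emph{free} if edge stabilizers are trivial. Two splittings are \emph{compatible} if they have a common refinement. A \emph{loop splitting} is a free splitting whose quotient graph is a single loop. It is determined by the conjugacy class of its vertex group, a corank one free factor. So an element of infinite order is small exactly when it preserves two loop splittings.

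The common refinement of two distinct compatible loop splittings is either a two-petal rose, or a circle with two edges and two nontrivial vertex groups. We call them \emph{rose-compatible} or \emph{circle-compatible} accordingly. The graphs $\ens\subseteq\NS$ have the loop splittings as vertices. Edges correspond to rose-compatibility in $\ens$ and to compatibility in $\NS$. A basis of $F_N$ determines a clique of size $N$ in $\ens$, and a Nielsen move changes only one vertex of this clique. Hence both graphs are connected, and they stay connected when one vertex is removed.

\begin{theo}[{\cite[Theorem~3.5]{HW}}]\label{theo:ens}
The natural map $\Out(F_N)\to\Aut(\ens)$ is an isomorphism.
\end{theo}

We denote by $\ia$ the kernel of the action of $\Out(F_N)$ on $H_1(F_N;\Z/3\Z)$. It is torsion-free and has finite index. We use the next lemma without further mention.

\begin{lemma}[{\cite[Lemma~2.6]{HW}}]
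Let $H\subseteq\ia$. If a finite-index subgroup of $H$ preserves a free splitting, then $H$ preserves it and acts trivially on its quotient graph.
\end{lemma}

\begin{lemma}\label{lemma:surgery}
If $H\subseteq\ia$ preserves two incompatible loop splittings $S$ and $S'$, then it preserves a loop splitting $S''\notin\{S,S'\}$ compatible with $S$.
\end{lemma}

\begin{proof}
Represent $S$ and $S'$ by spheres in $\sharp_N(S^1\times S^2)$, and surger $S$ along an innermost disc of $S'$. The two resulting spheres are disjoint from $S$, distinct from $S$ and $S'$, and $H$-invariant \cite[Lemma~9.2 and Remark~9.3]{HW}. Their homology classes modulo $2$ add up to that of $S$, so one of them is nonseparating.
\end{proof}

\subsection{Groups of twists}\label{sec:twists}

Let $R$ be a free splitting, and let $e$ be an oriented edge of $R$ with origin $w$; we call $e$ a \emph{half-edge at $w$}. Collapsing the other orbits of edges gives a decomposition $F_N=A\ast\langle t\rangle$ or $F_N=A\ast A'$ with $G_w\subseteq A$, in which $e$ goes from the vertex fixed by $A$ to the vertex fixed by $tAt^{-1}$ or by $A'$. For $z\in G_w$, the \emph{twist about $e$ with twistor $z$} is the outer automorphism $D_e(z)$ that is the identity on $A$ and sends $t$ to $z^{-1}t$, or every $a\in A'$ to $z^{-1}az$. The map $D_e$ is a homomorphism. If $\varphi\in\Out(F_N)$ preserves $R$ and acts trivially on $R/F_N$, we write $\varphi_e$ for its unique representative in $\Aut(F_N)$ that fixes $e$. It preserves $G_w$, and a direct computation gives
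\begin{equation}\label{eq:conj}
\varphi D_e(z)\varphi^{-1}=D_e(\varphi_e(z)),\qquad\text{hence}\qquad[\varphi,D_e(z)]=D_e(\varphi_e(z)z^{-1}).
\end{equation}
Levitt's description of the stabilizer of $R$ \cite{Lev} gives the following.

\begin{lemma}\label{lemma:levitt}
\begin{enumerate}
\item Twists about half-edges in distinct orbits commute. If $G_w$ is nonabelian and $e_1,\dots,e_d$ are half-edges at $w$ in distinct orbits, then $D_{e_1}\times\dots\times D_{e_d}$ is injective on $G_w^d$.
\item Consider the group of those $\varphi$ such that $\varphi_e$ is the identity on $G_w$ for every half-edge $e$ at every vertex $w$ with nonabelian stabilizer. The twists at vertices with cyclic stabilizer generate an abelian subgroup of finite index in it.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Lemmas~2.7, 2.9 and~7.7]{HW}}]\label{lemma:dehn}
\begin{enumerate}
\item A free splitting preserved by a nontrivial twist about a one-edge splitting $Z$ with maximal cyclic edge group is compatible with $Z$.
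\item An element that commutes with a nontrivial twist $D_e(z)$ preserves the conjugacy class of $\langle z\rangle$.
\item If $F_N=A\ast\langle t\rangle$ and $z$ is nonsimple in $A$, then the only free splitting preserved by $t\mapsto zt$ is the loop splitting with vertex group $A$.
\end{enumerate}
\end{lemma}

\begin{remark}\label{rk:dense}
Let $P$ be obtained from a finitely generated nonabelian free group $A$ by passing finitely many times to a finite-index or nontrivial normal subgroup. Then $P$ contains a nonsimple element of $A$ \cite[Proposition~7.3]{HW}. Moreover the limit set of $P$ is all of $\partial A$, so an automorphism of $A$ that fixes $P$ pointwise is the identity.
\end{remark}

\subsection{Stabilizers of relatively arational trees}

Let $\Phi$ be a finitely generated nonabelian free group, and let $\IA(\Phi)\subseteq\Out(\Phi)$ be the kernel of the action on homology modulo $3$. Free factor systems are proper and may be empty. A system is \emph{sporadic} if it is the set of vertex groups of a one-edge free splitting. Relative to a nonsporadic system there is always a two-edge free splitting. We use arational trees only through the next two statements.

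The first gathers \cite[Propositions~2.2, 2.5, 4.2 and Lemma~4.4]{HW} and \cite[Theorem~4.1 and Proposition~6.2]{GH}.

\begin{prop}\label{prop:action}
Let $H$ be a group with a homomorphism to $\IA(\Phi)$, and let $\calf$ be a maximal $H$-invariant free factor system. If $\calf$ is sporadic, then $H$ preserves a one-edge free splitting relative to $\calf$. Otherwise $H$ acts with unbounded orbits on the free factor graph of $(\Phi,\calf)$, which is hyperbolic, and the following hold.
\begin{enumerate}
\item Let $K_1\times\dots\times K_k$ be normal in $H$. If $K_j$ contains a loxodromic element, then $\prod_{i\neq j}K_i$ has a finite orbit in the boundary. If no factor contains one, then the whole product has a finite orbit in the boundary. If two factors contain one, then so does $H$ have a finite orbit in the boundary.
\item A subgroup with a finite orbit in the boundary has a finite-index subgroup $K$ preserving the homothety class of an arational $(\Phi,\calf)$-tree $T$. The group $[K,K]$ fixes $T$ up to isometry, and so does $K$ if it has no loxodromic element.
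\end{enumerate}
\end{prop}

\begin{prop}[{Guirardel--Levitt, Horbez--Wade; \cite[Lemma~5.3, Theorem~5.4 and Lemma~5.6]{HW}}]\label{prop:skeleton}
Let $K\subseteq\IA(\Phi)$ be a nontrivial subgroup that fixes an arational $(\Phi,\calf)$-tree up to isometry. Then there are a splitting $U$ of $\Phi$ relative to $\calf$ and a vertex $v$ of $U$ with the following properties.
\begin{enumerate}
\item The splitting $U$ and the orbit of $v$ are preserved by every element of $\Out(\Phi,\calf)$ that commensurates $K$.
\item The group $G_v$ is finitely generated, and the free factor system $\calf_v$ that $\calf$ induces on it is nonempty and nonsporadic. The stabilizers of the edges at $v$ belong to $\calf_v$.
\item A finite-index subgroup of $K$ has trivial image in $\Out(G_v)$.
\end{enumerate}
\end{prop}

In \cite{HW}, nonsporadicity is stated for the system of incident edge groups. The reason given there, namely that $G_v$ acts minimally with dense orbits on a nondegenerate subtree of the arational tree, applies equally to $\calf_v$. The splitting $U$ is nontrivial because $K$ is infinite, and this is why $\calf_v$ is nonempty.

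Write $\rho(\varphi)\in\Out(G_v)$ for the image of an element $\varphi$ preserving $U$ and the orbit of $v$. Let $R$ be a free splitting of $G_v$ relative to $\calf_v$. Each edge group at $v$ fixes a unique vertex of $R$, so there is a canonical way to blow up $v$ into $R$. Collapsing the edges that come from $U$ gives a free splitting $\hat R$ of $\Phi$ relative to $\calf$, whose orbits of edges are those of $R$. As the construction is canonical, we have:
\begin{itemize}
\item[$(\ast)$] If $\rho(\varphi)$ preserves $R$ and acts trivially on $R/G_v$, then $\varphi$ preserves $\hat R$, and for every half-edge $e$ of $R$ the restriction of $\varphi_e$ to $G_v$ is $\rho(\varphi)_e$. In particular, by \eqref{eq:conj}, the kernel of $\rho$ commutes with every twist $D_e(z)$ of $\hat R$ whose twistor $z$ lies in the stabilizer in $G_v$ of the origin of $e$.
\end{itemize}

\section{Twists in normal subgroups}\label{sec:normal}

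\emph{In this section we show that the twists contained in a normal subgroup are governed by a single set of twistors, and that one small element forces this set to meet the corank two free factors. We then give examples where it meets no smaller factor.}

\subsection{The set of twistors}

Given a normal subgroup $\Gamma$ of $\Out(F_N)$, let $\calk=\calk(\Gamma)$ be the set of all $z\in F_N$ for which there is a decomposition $F_N=A\ast\langle t\rangle$ with $z\in A$ such that the twist $t\mapsto zt$ lies in $\Gamma$. This set is invariant under $\Aut(F_N)$ and under inversion.

\begin{lemma}\label{lemma:twistors}
\begin{enumerate}
\item If $z\in\calk$, then every twist with twistor $z$, about any half-edge of any free splitting, lies in $\Gamma$. For every proper free factor $A$, the set $\calk\cap A$ is a characteristic subgroup of $A$.
\item Let $\varphi\in\Gamma$ preserve a free splitting and act trivially on its quotient graph. Let $e$ be a half-edge at a vertex $w$, and let $C\subseteq G_w$ be a nonabelian subgroup on which $\varphi_e$ restricts to a nontrivial automorphism. Then $\calk\cap C\neq\{1\}$.
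\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $F_N=A_1\ast\langle t_1\rangle=A_2\ast\langle t_2\rangle$ with $z\in A_1\cap A_2$. The smallest free factor containing $z$ is a free factor of both $A_1$ and $A_2$. Hence some automorphism fixes $z$ and sends $(A_1,t_1)$ to $(A_2,t_2)$. All twists with twistor $z$ about nonseparating half-edges are therefore conjugate. For a separating half-edge, with decomposition $F_N=A\ast A'$, a basis of $A'$ determines a rose with vertex group $A$, and
\begin{equation}\label{eq:product}
D_e(z)=D_{e_1}(z)\cdots D_{e_m}(z),
\end{equation}
where $e_1,\dots,e_m$ are the half-edges of this rose. This proves the first sentence of~(1), and the second follows.

For (2), pick $c\in C$ with $z:=\varphi_e(c)c^{-1}\neq 1$. By \eqref{eq:conj} and normality, $D_e(z)\in\Gamma$. If $e$ is nonseparating, then $z\in\calk$. Otherwise pick $c'\in C$ not commuting with $z$. By \eqref{eq:product}, the group $\Gamma$ contains $[D_e(z),D_{e_1}(c')]=D_{e_1}([z,c'])$, so $[z,c']\in\calk$.
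\end{proof}

\begin{lemma}\label{lemma:small}
Let $\Gamma$ be a normal subgroup of $\Out(F_N)$ containing a small element, and let $F_N=B\ast\langle s\rangle\ast\langle t\rangle$.
\begin{enumerate}
\item The set $\calk$ meets $B\ast\langle s\rangle$ nontrivially. If $N\ge 4$, it meets $B$ nontrivially.
\item There is a nonsimple element $z$ of $B$ such that $\Gamma$ contains the automorphism $t\mapsto ztz^{-1}$ that fixes $B\ast\langle s\rangle$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
By normality it suffices to prove each assertion for one decomposition. Let $\varphi\in\Gamma\cap\ia$ be small. By Lemma~\ref{lemma:surgery}, it preserves a two-petal rose or a circle with two edges. The vertex groups of these splittings have corank at least two.

Assume that $N\ge 4$. If some $\varphi_e$ is nontrivial on a nonabelian vertex group, then $\calk$ meets that group by Lemma~\ref{lemma:twistors}(2). Otherwise, by Lemma~\ref{lemma:levitt}(2), the splitting is a circle with exactly one cyclic vertex group, and a power of $\varphi$ is a twist about a half-edge at that vertex. In both cases $\calk$ meets a corank two free factor nontrivially. This proves~(1), and (2) follows from Remark~\ref{rk:dense} and Lemma~\ref{lemma:twistors}(1).

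Assume that $N=3$. After passing to a power, $\varphi$ is a product of twists. We claim that $\Gamma$ contains a nontrivial power of $t\mapsto ata^{-1}$ for some basis $\{a,s,t\}$. By Lemma~\ref{lemma:twistors}(1), this holds if $\calk$ contains a nontrivial power of a basis element.

In the circle case, $\varphi$ is $t\mapsto a^ktb^l$ in some basis $\{a,b,t\}$. If $k=0$ then $b^l\in\calk$. Otherwise, multiplying $\varphi$ by its conjugate under $b\mapsto b^{-1}$ shows that $a^{2k}\in\calk$.

In the rose case, $\varphi$ fixes $a$ and sends $t\mapsto a^{n_1}ta^{-n_2}$ and $s\mapsto a^{n_3}sa^{-n_4}$. We identify it with the class of $(n_1,n_2;n_3,n_4)$ in $\Z^4/\Z(1,1;1,1)$. Conjugating by the symmetries of the rose, we can swap $n_1$ with $n_2$, swap $n_3$ with $n_4$, or swap the two pairs. If $n_1=n_2$ and $n_3=n_4$, the claim holds. Otherwise $\Gamma$ contains $(m,-m;0,0)$ for some $m\neq 0$, and hence $(m,-m;m,-m)=(2m,0;2m,0)$. This element fixes $a$ and $s^{-1}t$ and sends $t$ to $a^{2m}t$, so $a^{2m}\in\calk$.

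The claim is assertion (2). Lemma~\ref{lemma:twistors}(2), applied to the loop splitting with vertex group $\langle a,s\rangle$, then gives (1).
\end{proof}

\subsection{Examples that are not twist-rich}\label{sec:examples}

These examples are not used in the proofs of the main theorems.

\begin{prop}
Let $N\ge 5$, let $r=N-2$, and let $p>r$ be a prime with $p\ge 665$. Let $w=[x_1,\dots,x_r]$ be the left-normed commutator, and let $\Gamma$ be the normal closure of the small element $x_N\mapsto w^px_N$. Then $\calk(\Gamma)$ meets $C:=\langle x_1,\dots,x_{N-3}\rangle$ trivially. In particular $\Gamma\cap\ia$ is not twist-rich in the sense of \cite{HW} or \cite{HHW}.
\end{prop}

\begin{proof}
Let $Q$ be Adian's $p$-periodic product of $C$ with three cyclic groups of order $p$, generated by the images of $x_{N-2}$, $x_{N-1}$ and $x_N$. By \cite{Adi,AA}, the kernel of $F_N\to Q$ is normally generated by $p^{\text{th}}$ powers, the group $C$ embeds in $Q$, and $g^p=1$ for every $g\in Q$ not conjugate into $C$.

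We claim that $\alpha(w)^p=1$ in $Q$ for every $\alpha\in\Aut(F_N)$. Consider the Magnus map $\mu\colon x_i\mapsto 1+X_i$ to the free associative $\mathbb{F}_p$-algebra on $X_1,\dots,X_N$, truncated above degree $r$. Its image has exponent $p$, so $\mu$ factors through $Q$. We have $\mu(\alpha(w))=1+[v_1,\dots,v_r]$ with $v_1,\dots,v_r$ linearly independent of degree one, and this element is central. If $\alpha(w)$ were conjugate into $C$ in $Q$, the tensor $[v_1,\dots,v_r]$ would thus lie in $V^{\otimes r}$, where $V$ is spanned by $X_1,\dots,X_{r-1}$. Contracting all slots but the $i^{\text{th}}$ with the dual forms $v_j^*$ gives $v_i\in V$ for all $i$. This is absurd, and the claim follows.

Let $K$ be the subgroup generated by all $\alpha(w)^p$. It is characteristic, $Q$ is a quotient of $F_N/K$, and $\Gamma$ acts on $F_N/K$ by inner automorphisms. Let $z\in\calk(\Gamma)\cap C$. Then some $g\in Q$ commutes with $x_1,\dots,x_{N-1}$ and satisfies $gx_Ng^{-1}=zx_N$. Looking at homology modulo $p$, one of $g$ and $gx_{N-1}$ is not conjugate into $C$. As $x_{N-1}$ has order $p$ and commutes with $g$, either case gives $g^p=1$. Hence $z^px_N=g^px_Ng^{-p}=x_N$ in $Q$, and so $z=1$.
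\end{proof}

\begin{remark}
Let $N=3$, let $p\ge 665$ be odd, and let $\Gamma$ be the normal closure of $x_3\mapsto x_1^px_3x_1^{-p}$. It lies in $\IA_3$, so it contains no power of a Nielsen automorphism. It also has infinite index in $\IA_3$. Indeed, it acts by inner automorphisms on the free Burnside group $B(3,p)$, in which centralizers of nontrivial elements are cyclic \cite{Adi2}. So $x_3\mapsto zx_3$, with $z\in\langle x_1,x_2\rangle$, lies in $\Gamma$ only if $z$ is trivial in $B(3,p)$, whereas the commutator subgroup of $B(2,p)$ is infinite \cite{Adi2}. Thus the rank three theorems of \cite{HW,HHW} do not apply to $\Gamma$.
\end{remark}

\section{Direct products of three free groups}\label{sec:products}

\emph{In this section we prove that in a product of three nonabelian free groups acting on a nonsporadic pair, some factor has a nonabelian subgroup that fixes a free splitting other than a one-edge amalgam.}

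\medskip

Let $\Phi$ be a finitely generated nonabelian free group and $\calf_0$ a free factor system of $\Phi$. Let $\Pi_1,\Pi_2,\Pi_3$ be nonabelian free groups, and fix a homomorphism $\Pi_1\times\Pi_2\times\Pi_3\to\Out(\Phi,\calf_0)$. It need not be injective.

\begin{lemma}\label{lemma:two-of-three}
After reordering the $\Pi_i$ and replacing each by a nonabelian subgroup, either $\Pi_1\times\Pi_2\times\Pi_3$ preserves a one-edge free splitting relative to $\calf_0$, or $\Pi_1\times\Pi_2$ preserves a two-edge free splitting relative to $\calf_0$. In both cases the action on the quotient graph is trivial.
\end{lemma}

\begin{proof}
We may assume that the image lies in $\IA(\Phi)$. Let $\calf\ge\calf_0$ be a maximal invariant free factor system. If $\calf$ is sporadic, the first alternative holds. Otherwise, by Proposition~\ref{prop:action}, we may assume that the image $K$ of $\Pi_1\times\Pi_2$ fixes an arational $(\Phi,\calf)$-tree up to isometry. If $K$ is trivial, any two-edge free splitting relative to $\calf$ will do. If not, take $(U,v)$ as in Proposition~\ref{prop:skeleton}, and a two-edge free splitting $R$ of $G_v$ relative to $\calf_v$. By $(\ast)$, a finite-index subgroup of $K$ preserves $\hat R$ and acts trivially on its quotient graph.
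\end{proof}

Call a free splitting \emph{good} if it is a loop splitting, or if its quotient graph is a segment with two edges and three nontrivial vertex groups. Every free splitting other than a one-edge amalgam collapses onto a good one.

\begin{remark}\label{rk:slide}
Let $C$ be a vertex group of a good splitting relative to $\calf_0$. Then $C$ is the group of a vertex of valence two in the quotient graph of some good splitting relative to $\calf_0$. Indeed, in a decomposition $\Phi=C_1\ast C_2\ast C_3$, any of the three factors can be placed in the middle of the segment.
\end{remark}

\begin{prop}\label{prop:good}
If $\calf_0$ is nonsporadic, then some $\Pi_i$ has a nonabelian subgroup that preserves a good splitting relative to $\calf_0$ and acts trivially on its quotient graph.
\end{prop}

\begin{proof}
It suffices to find an invariant free splitting that is not a one-edge amalgam. By Lemma~\ref{lemma:two-of-three}, we may assume that the whole product preserves an amalgam $\Phi=\Phi_1\ast\Phi_2$ relative to $\calf_0$, without exchanging the factors. As $\calf_0$ is nonsporadic, we may assume that $\Phi_1$ does not belong to $\calf_0$. If $\Phi_1$ is cyclic, then the loop splitting with vertex group $\Phi_2$ is invariant and relative to $\calf_0$.

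Suppose that $\Phi_1$ is nonabelian. Taking the representatives that preserve both $\Phi_1$ and $\Phi_2$ gives a homomorphism from the product to $\Aut(\Phi_1)$. Apply Lemma~\ref{lemma:two-of-three} to the induced map to $\Out(\Phi_1)$ and to the free factor system induced by $\calf_0$. We may then assume that $\Pi_1\times\Pi_2$ preserves a free splitting $R_1$ of $\Phi_1$ relative to this system. Through $\Aut(\Phi_1)$, it acts on the tree $R_1$ without inversions.

If $\Pi_1$ contains a hyperbolic element, then $\Pi_2$ acts on its axis by translations, so $[\Pi_2,\Pi_2]$ fixes a vertex. Otherwise every finitely generated subgroup of $\Pi_1$ fixes a vertex. In either case a nonabelian subgroup $\Pi$ of some factor fixes a vertex $x$ of $R_1$. Blow up the vertex $\Phi_1$ of the amalgam into $R_1$, and attach the edge of the amalgam at $x$. The result is a $\Pi$-invariant free splitting relative to $\calf_0$ with at least two orbits of edges.
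\end{proof}

\section{Characterizing stabilizers of loop splittings}\label{sec:vertices}

\emph{In this section we give an algebraic property that holds for stabilizers of loop splittings, and that forces a subgroup of a normal subgroup to preserve a loop splitting.}

\medskip

Consider the following property of a subgroup $H$ of a group $\Gamma_0$.

\begin{itemize}
\item[$\Pstab$] The group $H$ has nonabelian free normal subgroups $K_1$ and $K_2$ such that:
\begin{enumerate}
\item for $i\in\{1,2\}$ and every nontrivial normal subgroup $P$ of $K_i$, the centralizer $C_{\Gamma_0}(P)$ equals $K_{3-i}$;
\item if $N\ge 4$, there are pairwise commuting nonabelian free subgroups $P_1\subseteq K_1$, $P_2\subseteq K_2$ and $Q_1,Q_2\subseteq H$, with $Q_j\cap K_i=\{1\}$ for all $i$ and $j$.
\end{enumerate}
\end{itemize}

The first condition is a variant of one in \cite[Section~8]{HW}. The second replaces their product of $2N-4$ free groups by a product of four.

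For the rest of the section, $\Gamma\subseteq\ia$ is a normal subgroup of $\Out(F_N)$, and $\Gamma_0$ is a finite-index subgroup of $\Gamma$.

\subsection{Stabilizers satisfy $\Pstab$}

\begin{prop}\label{prop:satisfied}
Assume that $\Gamma$ contains a small element, and let $S$ be a loop splitting. Then $\Stab_{\Gamma_0}(S)$ satisfies $\Pstab$ in $\Gamma_0$, and it preserves no other loop splitting.
\end{prop}

\begin{proof}
Write $F_N=A\ast\langle t\rangle$ for the decomposition given by $S$. Let $e_1,e_2$ be the two half-edges, and let $K_i:=\Gamma_0\cap D_{e_i}(A)$. These groups commute, and they are normal in $\Stab_{\Gamma_0}(S)$ by \eqref{eq:conj}. By Lemma~\ref{lemma:small}, each is isomorphic to a finite-index subgroup of the nontrivial normal subgroup $\calk\cap A$ of $A$.

Let $P$ be a nontrivial normal subgroup of $K_1$; the case of $K_2$ is symmetric. Remark~\ref{rk:dense} applies to its group of twistors. By Lemma~\ref{lemma:dehn}(3), $S$ is the only $P$-invariant free splitting, which proves the last assertion. Any $\varphi\in C_{\Gamma_0}(P)$ therefore preserves $S$. By \eqref{eq:conj}, $\varphi_{e_1}$ fixes all twistors of $P$, so it is the identity on $A$. It also fixes $e_1$, so it sends $t$ into $tA$. Thus $\varphi\in K_2$.

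Let $N\ge 4$, and write $A=B\ast\langle s\rangle$. Intersect $\Gamma_0$ with the groups of twists about the four half-edges of the rose $B\ast\langle s\rangle\ast\langle t\rangle$. By Lemma~\ref{lemma:small} we get four commuting nonabelian free groups: $P_1,P_2$ from the petal $t$, and $Q_1,Q_2$ from the petal $s$. Nontrivial elements of $Q_j$ are nontrivial in $\Out(A)$, so they do not lie in $K_i$.
\end{proof}

\subsection{The converse}

\begin{prop}\label{prop:converse}
Every subgroup $H\subseteq\Gamma_0$ that satisfies $\Pstab$ in $\Gamma_0$ preserves a loop splitting.
\end{prop}

No small element is assumed here. We have $K_1\cap K_2=\{1\}$, as $K_1$ has trivial center. Since $\Gamma$ is torsion-free and $\Gamma_0$ has finite index, the first condition of $\Pstab$ has the following consequences, for all nontrivial normal subgroups $K_1'$ of $K_1$ and $K_2'$ of $K_2$.
\begin{itemize}
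\item[(C1)] Every element of $C_\Gamma(K'_i)$ has a nontrivial power in $K_{3-i}$. In particular $C_\Gamma(K_i')$ contains no $\Z^2$.
\item[(C2)] The centralizer $C_\Gamma(K_1'K_2')$ is trivial.
\end{itemize}

\begin{lemma}\label{lemma:separating}
Let $N\ge 4$. If $H$ preserves a one-edge free splitting, then it preserves a loop splitting.
\end{lemma}

\begin{proof}
We may assume that $H$ preserves a splitting $F_N=A_1\ast A_2$. If one factor is cyclic, the other has corank one and we are done. Otherwise $H$ lies in the subgroup $\Aut(A_1)\times\Aut(A_2)$ of $\Out(F_N)$. Let $p_1$ and $p_2$ be the projections to the two factors, which we view as subgroups.

We first show that $K_1$ meets one of the two factors nontrivially. If it meets $\Aut(A_2)$ trivially, then $p_1$ is injective on $K_1$. Take noncommuting $k,k'\in K_1$. The element $[k,p_1(k')]=p_1([k,k'])$ is nontrivial and lies in $\Gamma$ by normality. It centralizes $K_2$, because $k$ and $k'$ do so in each coordinate. By (C1), it has a nontrivial power in $K_1\cap\Aut(A_1)$. The same argument applies to $K_2$. So for each $i$ there is $j(i)$ such that $K_i':=K_i\cap\Aut(A_{j(i)})$ is nontrivial.

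Suppose that $j(1)=j(2)$, say both equal to $1$. Then $[H,\Aut(A_2)]\subseteq\Gamma\cap\Aut(A_2)$, and this group is trivial by (C2). As $\Aut(A_2)$ has trivial center, $H\subseteq\Aut(A_1)$. So $H$ preserves every corank one free factor of the form $A_1\ast A_2'$ with $A_2'\subseteq A_2$.

Otherwise we may assume that $j(i)=i$. For $x,y\in Q_1$, the element $c:=[x,p_2(y)]=p_2([x,y])$ lies in $\Gamma$ and centralizes $K_1'$, so it has a nontrivial power in $K_2$. It also centralizes $P_2$, a nonabelian subgroup of the free group $K_2$. Hence $c=1$. Thus $[Q_1,Q_1]\subseteq\Aut(A_1)$ centralizes $K_2'$, and so lies in $K_1$. This contradicts $Q_1\cap K_1=\{1\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
Let $N=3$. By \cite[Theorem~6.1]{HW}, a direct product of two nonabelian free groups in $\Out(F_3)$ virtually preserves a loop splitting. So $K_1\times K_2$ preserves one. If it preserved two, then by Lemma~\ref{lemma:surgery} it would preserve a splitting with cyclic vertex groups, and it would be virtually abelian by Lemma~\ref{lemma:levitt}(2). The invariant loop splitting is therefore unique, and so it is $H$-invariant.

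Let $N\ge 4$, and let $\calf$ be a maximal $H$-invariant free factor system. By Lemma~\ref{lemma:separating}, it suffices to show that $\calf$ is sporadic. Assume that it is not.

\smallskip\noindent\emph{Step 1: an invariant splitting.} Up to exchanging $K_1$ and $K_2$, there is a nontrivial subgroup $K\subseteq K_1$ that is commensurated by $H$ and fixes an arational $(F_N,\calf)$-tree up to isometry. This follows from Proposition~\ref{prop:action}, as in the proof of \cite[Proposition~8.2]{HW}. Indeed, if both $K_i$ contain loxodromic elements, then a finite-index normal subgroup $H_0$ of $H$ preserves the homothety class of an arational tree, and we take for $K$ the commutator subgroup of $K_1\cap H_0$. If $K_1$ contains no loxodromic element, then it has a finite orbit in the boundary, and we can take $K$ of finite index in $K_1$.

Let $(U,v)$ be given by Proposition~\ref{prop:skeleton}. We get a homomorphism $\rho\colon H\to\Out(G_v)$. Its kernel $L$ meets $K_1$ in a nontrivial normal subgroup.

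\smallskip\noindent\emph{Step 2: the map $\rho$ is injective on $K_2$, $Q_1$ and $Q_2$.} Suppose that $L\cap K_2\neq\{1\}$. Then $C_\Gamma(L)$ is trivial by (C2). As $\calf_v$ is nonempty and nonsporadic, there is a one-edge free splitting $R$ of $G_v$ relative to $\calf_v$ with a nonabelian vertex group that contains a nonperipheral element $z$. Let $D=D_e(z)$ be a corresponding twist of $\hat R$. It is nontrivial, and it centralizes $L$ by $(\ast)$. As $L$ is normal in $H$, for every $h\in H$ the commutator $[h,D]$ centralizes $L$. It lies in $\Gamma$, so it is trivial.

By Lemma~\ref{lemma:dehn}(2), $H$ preserves the conjugacy class of $\langle z\rangle$. It therefore preserves the smallest free factor system that carries both $\calf$ and $z$. This system is proper, because $\calf$ and $z$ are elliptic in $\hat R$, and it is strictly larger than $\calf$. This contradicts maximality.

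Hence $L\cap K_2=\{1\}$. As both groups are normal in $H$, they commute, so $L\subseteq K_1$. Thus $L\cap Q_j=\{1\}$.

\smallskip\noindent\emph{Step 3: two commuting twists.} After passing to finite-index subgroups, $\rho$ maps $P_2\times Q_1\times Q_2$ to $\Out(G_v,\calf_v)$. By Proposition~\ref{prop:good} and Step~2, there is a nonabelian free subgroup $\Pi\subseteq H$ such that $\rho$ is injective on $\Pi$, and $\rho(\Pi)$ preserves a good splitting $R$ of $G_v$ relative to $\calf_v$ and acts trivially on $R/G_v$. By Lemma~\ref{lemma:levitt}(2), applied in $\Out(G_v)$, there are $\varphi\in\Pi$, a nonabelian vertex group $C$ of $R$, and a half-edge $e$ at that vertex such that $\rho(\varphi)_e$ is nontrivial on $C$. By $(\ast)$ and Lemma~\ref{lemma:twistors}(2), applied to $\hat R$, there is a nontrivial $z\in\calk(\Gamma)\cap C$.

By Remark~\ref{rk:slide}, there is a free splitting $R'$ of $G_v$ relative to $\calf_v$ with two half-edges $e'$ and $e''$, in distinct orbits, at a vertex with stabilizer $C$. Consider the twists $D_{e'}(z)$ and $D_{e''}(z)$ of $\hat R'$. They lie in $\Gamma$ by Lemma~\ref{lemma:twistors}(1), they generate $\Z^2$ by Lemma~\ref{lemma:levitt}(1), and they centralize $L\cap K_1$ by $(\ast)$. This contradicts (C1).
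\end{proof}

\section{Characterizing rose-compatibility}\label{sec:edges}

\emph{In this section we recover the edges of $\ens$ from the inclusions between intersections of stabilizers. These inclusions define a graph that lies between $\ens$ and $\NS$, and we show that every such graph determines $\ens$.}

\medskip

\begin{lemma}\label{lemma:partial}
Let $F_N=B\ast\langle s\rangle\ast\langle t\rangle$, and let $S$ and $S'$ be the loop splittings with vertex groups $A=B\ast\langle s\rangle$ and $B\ast\langle t\rangle$. Let $z$ be nonsimple in $B$, and let $D$ fix $A$ pointwise and send $t$ to $ztz^{-1}$. Let $x\notin\{S,S'\}$ be a loop splitting.
\begin{enumerate}
\item No nontrivial power of $D$ preserves $x$.
\item If $z$ is hyperbolic in a loop splitting $\sigma$, then $D^n\sigma$ is incompatible with $x$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_0$ generate the maximal cyclic subgroup containing $z$. Then $D$ is a twist about the splitting $Z=A\ast_{\langle z_0\rangle}\langle z_0,t\rangle$. A loop splitting compatible with $Z$ comes from a loop splitting of one of the two vertex groups in which $z_0$ is elliptic. For $\langle z_0,t\rangle$ the only one has vertex group $\langle z_0\rangle$, and it yields $S$. For $A$ the only one has vertex group $B$, since $z_0$ is nonsimple in $B$, and it yields $S'$. So $x$ is incompatible with $Z$, and (1) follows from Lemma~\ref{lemma:dehn}(1).

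For every $g\in F_N$, writing $g$ in normal form for $Z$ shows that translation lengths satisfy $\|D^{\pm n}(g)\|_\sigma=n\|z\|_\sigma\|g\|_Z+O(1)$; this is the computation behind the parabolic orbits theorem of \cite{CL}. So $D^n\sigma$ converges projectively to $Z$. Compatibility passes to limits of irreducible trees \cite[Corollary~A.12]{GL}, and (2) follows.
\end{proof}

Given $\Gamma_0\subseteq\ia$, let $Y(\Gamma_0)$ be the graph whose vertices are the loop splittings, where $S\neq S'$ are adjacent if $\Stab_{\Gamma_0}(S)\cap\Stab_{\Gamma_0}(S')$ preserves no third loop splitting.

\begin{lemma}\label{lemma:between}
If $\Gamma_0\subseteq\ia$ has finite index in a normal subgroup of $\Out(F_N)$ containing a small element, then $\ens\subseteq Y(\Gamma_0)\subseteq\NS$.
\end{lemma}

\begin{proof}
The first inclusion follows from Lemmas~\ref{lemma:small}(2) and~\ref{lemma:partial}(1), and the second from Lemma~\ref{lemma:surgery}.
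\end{proof}

\begin{prop}\label{prop:edges}
Let $Y$ be a graph with $\ens\subseteq Y\subseteq\NS$. Let $SS'$ be an edge of $Y$, and let $\mathcal{L}$ be the set of common neighbours of $S$ and $S'$ in $Y$. Then $S$ and $S'$ are circle-compatible if and only if there are $x,y\in\mathcal{L}$ such that every vertex of $\mathcal{L}$ is equal or adjacent to $x$ or to $y$.
\end{prop}

\begin{proof}
Suppose that the common refinement of $S$ and $S'$ is a circle, with vertex groups $C_1$ and $C_2$. Let $x_i$ be obtained by blowing up a loop at the vertex $C_i$. It is rose-compatible with $S$ and with $S'$, so it lies in $\mathcal{L}$. Any $\sigma\in\mathcal{L}$ is compatible with the circle \cite[Proposition~A.17]{GL}, so it comes from a blowup at some $C_i$. Performing also the blowup that defines $x_{3-i}$ gives a graph in which $\sigma$ is a nonseparating edge and $x_{3-i}$ is a loop. Hence $\sigma$ is rose-compatible with $x_{3-i}$.

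Suppose now that $S$ and $S'$ are rose-compatible, and use the notation of Lemma~\ref{lemma:partial}. Let $\sigma$ be obtained by blowing up a loop at the vertex $B$ of the rose. Then $z$ is hyperbolic in $\sigma$, and $D^n\sigma$ is rose-compatible with $S$ and $S'$ for all $n$. Given $x,y\in\mathcal{L}$, for large $n$ the vertex $D^n\sigma\in\mathcal{L}$ is compatible with neither of them, by Lemma~\ref{lemma:partial}(2).
\end{proof}

\section{Large angles in the free splitting graph}\label{sec:angles}

\emph{In this section, which is independent of Sections~\ref{sec:normal} to~\ref{sec:edges}, we show that the twists whose twistors are consequences of a large power of a nonsimple element form a spinning family.}

\subsection{Twisting numbers}

Let $\Phi$ be a finitely generated nonabelian free group. Every edge of a free splitting $T$ of $\Phi$ cuts $\partial\Phi$ into two clopen \emph{half-spaces}. Two half-spaces of the same splitting never \emph{cross}: one of them, or its complement, is disjoint from the other or from its complement.

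Let $y$ be hyperbolic in $T$. A \emph{$y$-cut} of $T$ is the half-space $W$ containing $y^{+\infty}$ of an edge on the axis of $y$. We have $yW\subseteq W$. For $\xi,\eta\in\partial\Phi\setminus\{y^{\pm\infty}\}$, set
\[h_W(\xi):=\max\{k\in\Z:\xi\in y^kW\},\qquad\Delta_W(\xi,\eta):=h_W(\eta)-h_W(\xi).\]
If $T$ is a Cayley tree, then $\Delta_W(\xi,\eta)$ differs by less than $1$ from the signed distance between the projections of $\xi$ and $\eta$ to the axis of $y$, divided by the translation length $\|y\|_T$.

\begin{lemma}\label{lemma:cuts}
Let $W$ and $W'$ be $y$-cuts of free splittings $T$ and $T'$.
\begin{enumerate}
\item If $T$ and $T'$ are compatible, then $|\Delta_W-\Delta_{W'}|\le 1$.
\item If $y$ is nonsimple, then $|\Delta_W-\Delta_{W'}|\le 4$.
\end{enumerate}
\end{lemma}

The second assertion says that twisting about a nonsimple element is bounded. Closely related statements are due to Clay and Pettet \cite{CP}, and to Genevois and Horbez \cite{GeH}, who call this persistence of long intersections and prove it for sufficiently generic elements. We give a short proof by a variant of the cut vertex argument of Whitehead and Stallings.

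\begin{proof}
Replacing $W$ by $y^kW$ does not change $\Delta_W$. In (1), both edges lie on the axis of $y$ in a common refinement. So we may assume that $yW\subseteq W'\subseteq W$, and then $h_W-h_{W'}\in\{0,1\}$.

For (2), choose a basis in which the Whitehead graph of $y$ is connected with no cut vertex; any basis that minimizes the cyclic length of $y$ has this property \cite{Sta}. Let $T_0$ be its Cayley tree, let $V$ be a $y$-cut of $T_0$, and let $\ell=\|y\|_{T_0}$. It suffices to show that $|\Delta_W-\Delta_V|\le 2$.

Say that $W$ crosses an edge of $T_0$ if it crosses its half-spaces. The crossed edges form a finite subtree of $T_0$. We claim that it does not contain $\ell+1$ consecutive edges of the axis of $y$. If it is nonempty, let $x$ be one of its leaves and $a$ the crossed edge at $x$. For every other edge $b$ at $x$, the half-space $V_b$ that faces away from $x$ is contained in $W$ or in its complement. Both cases occur, because $a$ is crossed. Since $a$ is not a cut vertex of the Whitehead graph, the axis of $y$ takes a translate of some turn $\{b,c\}$ at $x$ with $V_b\subseteq W$ and $V_c\cap W=\emptyset$, and it does so once in every period. If the claim failed, some translate $gW$ would cross both $b$ and $c$. Then $gW$ and its complement would each meet both $V_b$ and $V_c$, so $gW$ would cross $W$. This is impossible, and the claim is proved.

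If $W$ does not cross $y^jV$, then one of these two sets contains the other, since both contain $y^{+\infty}$ and neither contains $y^{-\infty}$. Let $k$ be maximal with $W\subseteq y^kV$. By the claim and convexity, $W$ does not cross both $y^{k+1}V$ and $y^{k+2}V$. So $y^{k+2}V\subseteq W\subseteq y^kV$, and the estimate follows.
\end{proof}

\subsection{Small cancellation}

Let $F_N=A\ast\langle t\rangle$, and let $S$ be the corresponding loop splitting. Let $w$ be a nonsimple element of $A$ that is not a proper power. Let $\caly$ be the $\Aut(A)$-orbit of $\{w,w^{-1}\}$, and let $K_n$ be the characteristic subgroup of $A$ generated by the $y^n$ with $y\in\caly$.

\begin{lemma}\label{lemma:greendlinger}
Let $n\ge 42$, let $T$ be the Cayley tree of any basis of $A$, and let $u\in K_n\setminus\{1\}$. Then there is $y\in\caly$ whose axis shares with $[1,u]$ a segment of length greater than $\frac n2\|y\|_T$.
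\end{lemma}

\begin{proof}
Let $y,y'\in\caly$ have distinct axes. Choose a Cayley tree $T'$ in which $y'$ has the least translation length among the elements of $\caly$. As $y$ and $y'$ do not commute, their axes in $T'$ overlap in length less than $\|y\|_{T'}+\|y'\|_{T'}\le 2\|y\|_{T'}$. So $|\Delta_{V'}(y'^{-\infty},y'^{+\infty})|\le 2$ for a $y$-cut $V'$ of $T'$. By Lemma~\ref{lemma:cuts}(2), the same quantity is at most $6$ for a $y$-cut of $T$. The axes in $T$ thus overlap in length less than $7\|y\|_T$. Hence the cyclic words $y^n$, for $y\in\caly$, satisfy the condition $C'(1/6)$, and Greendlinger's lemma \cite[Chapter~V]{LS} applies.
\end{proof}

Let $d^S$ be the path metric of the connected graph $\NS\setminus\{S\}$.

\begin{prop}\label{prop:spin}
Let $n\ge 42$. Let $\gamma$ fix $A$ pointwise and send $t$ to $utu'$, where $u,u'\in K_n$ are not both trivial. Then $d^S(x,\gamma x)\ge n/2-5$ for every neighbour $x$ of $S$ in $\NS$.
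\end{prop}

\begin{proof}
Replacing $t$ by $t^{-1}$ if necessary, assume that $u\neq 1$. Let $e$ be the edge of $S$ from the vertex fixed by $A$ to its translate by $t$. In the common refinement $\hat T$ of $S$ and $x$, the origin of $e$ has stabilizer a nontrivial proper free factor $B$ of $A$. Choose a basis of $A$ that contains an element $b\in B$. Let $T$ be its Cayley tree, and let $y$ be given by Lemma~\ref{lemma:greendlinger}.

The element $y$ is hyperbolic in every loop splitting other than $S$. Indeed, a free factor of $F_N$ that contains $y$ meets $A$ in a free factor of $A$, and so contains $A$. Let $W$ be a $y$-cut of $x$. As $\gamma$ fixes $y$, the set $\gamma(W)$ is a $y$-cut of $\gamma x$. Let $\eta=t^{+\infty}$ and $\xi=b^{+\infty}$. As $\gamma$ fixes $\xi$, we have $\Delta_{\gamma(W)}(\xi,\gamma\eta)=\Delta_W(\xi,\eta)$. Applying Lemma~\ref{lemma:cuts}(1) along a path from $x$ to $\gamma x$ that avoids $S$, we get
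\begin{equation}\label{eq:lip}
|\Delta_W(\eta,\gamma\eta)|=|\Delta_W(\xi,\gamma\eta)-\Delta_{\gamma(W)}(\xi,\gamma\eta)|\le\max\{1,d^S(x,\gamma x)\}.
\end{equation}

The axis of $y$ in $\hat T$ lies in the subtree that collapses to the vertex of $S$ fixed by $A$. The point $\eta$ lies beyond the edge $e$, and $\gamma\eta=(utu')^{+\infty}$ lies beyond the edge $ue$. Therefore
\[h_W(\eta)=h_W(b^{\pm\infty})\qquad\text{and}\qquad h_W(\gamma\eta)=h_W(ub^{\pm\infty}).\]
In $T$, the vertex $1$ lies on the axis of $b$ and the vertex $u$ lies on its translate by $u$. Their projections to the axis of $y$ are more than $\frac n2\|y\|_T$ apart. So the same holds for the projections of some $\beta_1\in\{b^{\pm\infty}\}$ and some $\beta_2\in\{ub^{\pm\infty}\}$. Thus $|\Delta_V(\beta_1,\beta_2)|>n/2-1$ for a $y$-cut $V$ of $T$. Now $W\cap\partial A$ is a $y$-cut of a free splitting of $A$, and $y$ is nonsimple in $A$. By Lemma~\ref{lemma:cuts}(2), we obtain $|\Delta_W(\eta,\gamma\eta)|=|\Delta_W(\beta_1,\beta_2)|>n/2-5$. We conclude with \eqref{eq:lip}.
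\end{proof}

\subsection{Spinning families}

We will use the following theorem about the projection complexes of \cite{BBF}.

\begin{theo}[{Clay--Mangahas--Margalit \cite[Theorem~1.6]{CMM}}]\label{theo:cmm}
Let a group $G$ act on a set $\mathbb{Y}$. For $S\in\mathbb{Y}$, let $d_S$ be a symmetric nonnegative function on $(\mathbb{Y}\setminus\{S\})^2$ satisfying the triangle inequality, and assume that this family is $G$-invariant. Assume that there is $\theta$ such that for all distinct $S,S',S''$, one has $d_S(S',S')\le\theta$ and $\min\{d_S(S',S''),d_{S'}(S,S'')\}\le\theta$, and only finitely many $\sigma$ satisfy $d_\sigma(S',S'')>\theta$.

Then there is a constant $L$ with the following property. Let $R_S\subseteq\Stab_G(S)$ be subgroups with $gR_Sg^{-1}=R_{gS}$, such that $d_S(S',\gamma S')\ge L$ for all $S'\neq S$ and all nontrivial $\gamma\in R_S$. Then the group they generate is isomorphic to the free product of the $R_S$, where $S$ runs over representatives of its orbits in $\mathbb{Y}$.
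\end{theo}

Take for $\mathbb{Y}$ the set of loop splittings. Let $\pi_S(S')$ be the set of neighbours of $S$ that lie on geodesics of $\NS$ from $S$ to $S'$. Let $d_S(S',S'')$ be the $d^S$-diameter of $\pi_S(S')\cup\pi_S(S'')$. The proof of the next lemma is the usual argument for angles in a hyperbolic graph (compare \cite{Dah}).

\begin{lemma}\label{lemma:axioms}
These functions satisfy the hypotheses of Theorem~\ref{theo:cmm}, with $G=\Out(F_N)$.
\end{lemma}

\begin{proof}
The graph of all one-edge free splittings is hyperbolic \cite{HM}, and the inclusion of $\NS$ into it is a quasi-isometry. Indeed, every two-edge free splitting is compatible with a loop splitting, and the loop splittings compatible with a given one-edge amalgam form a set of diameter at most $2$ in $\NS$. So triangles in $\NS$ are $\delta$-slim for some integer $\delta\ge1$. Let $\theta=8\delta+4$.

We claim that if some geodesic $c$ from $S'$ to $S''$ avoids $S$, then $d^S(x_1,x_2)\le\theta$ for all $x_1\in\pi_S(S')$ and $x_2\in\pi_S(S'')$. Let $c_1$ and $c_2$ be geodesics from $S$ to $S'$ and $S''$ through $x_1$ and $x_2$. Let $a_i$ be the point of $c_i$ at distance $\delta+1$ from $S$, or the far end of $c_i$ if it is shorter. A path of length at most $\delta$ avoiding $S$ joins $a_i$ to a point $a_i'\in c_{3-i}\cup c$, and $a_i'$ is within $2\delta+1$ of $S$. If some $a_i'$ lies on $c_{3-i}$, we get a path from $x_1$ to $x_2$ that avoids $S$ and has length at most $4\delta+2$. Otherwise we join $a_1'$ to $a_2'$ along $c$, and the total length is at most $\theta$. This proves the claim.

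Taking $S'=S''$ gives $d_S(S',S')\le\theta$, so all the $d_S$ are finite. If $d_S(S',S'')>\theta$, then $S$ lies on every geodesic from $S'$ to $S''$. This gives the finiteness condition. It also shows that $S$ is strictly closer to $S''$ than $S'$ is, so we cannot have $d_{S'}(S,S'')>\theta$ as well. The other conditions are immediate.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\emph{We now assemble the previous sections and prove the two theorems of the introduction.}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $f\colon\Gamma_1\to\Gamma_1'$ be an isomorphism between finite-index subgroups of $\Gamma$ and $\Gamma'$. Let $\Gamma_0$ consist of the elements $\gamma\in\Gamma_1$ such that both $\gamma$ and $f(\gamma)$ lie in $\ia$, and let $\Gamma_0':=f(\Gamma_0)$. These groups are normal in $\Gamma_1$ and $\Gamma_1'$. They have finite index in the normal subgroups $\Gamma\cap\ia$ and $\Gamma'\cap\ia$ of $\Out(F_N)$. Property $\Pstab$ is preserved by isomorphisms. By Propositions~\ref{prop:satisfied} and~\ref{prop:converse}, for every loop splitting $S$ there is a loop splitting $\Theta(S)$ with
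\[f(\Stab_{\Gamma_0}(S))\subseteq\Stab_{\Gamma_0'}(\Theta(S)).\]

We first show that $\Gamma'$ contains a small element. If not, a nontrivial subgroup of $\Gamma'_0$ preserves at most one loop splitting. Then $\Theta(S)$ is unique, so $\Theta(\gamma S)=f(\gamma)\Theta(S)$ for all $\gamma\in\Gamma_0$. The $\Gamma_0$-stabilizers of rose-compatible splittings intersect nontrivially by Lemma~\ref{lemma:small}(2), so $\Theta$ is constant on the connected graph $\ens$. Hence $\Gamma_0'$ preserves a loop splitting, and so does $\Gamma'\cap\ia$. Being normal, this group preserves all loop splittings, so it is trivial by Theorem~\ref{theo:ens}. This is absurd, as $\Gamma$ is infinite.

We can therefore apply the same argument to $f^{-1}$. We find a loop splitting $S''$ with
\[\Stab_{\Gamma_0}(S)\subseteq f^{-1}(\Stab_{\Gamma_0'}(\Theta(S)))\subseteq\Stab_{\Gamma_0}(S'').\]
By the last assertion of Proposition~\ref{prop:satisfied}, $S''=S$. So $f(\Stab_{\Gamma_0}(S))=\Stab_{\Gamma_0'}(\Theta(S))$, this equality determines $\Theta(S)$, and $\Theta$ is a bijection. It follows that $\Theta$ is an isomorphism from $Y(\Gamma_0)$ to $Y(\Gamma_0')$. By Lemma~\ref{lemma:between} and Proposition~\ref{prop:edges}, it is an automorphism of $\ens$. By Theorem~\ref{theo:ens}, it is induced by some $g\in\Out(F_N)$.

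Let $\gamma\in\Gamma_1$. Conjugating stabilizers by $\gamma$ and by $f(\gamma)$ shows that $\Theta(\gamma S)=f(\gamma)\Theta(S)$ for all $S$. So $g\gamma$ and $f(\gamma)g$ act in the same way on $\ens$, and $f(\gamma)=g\gamma g^{-1}$.

Finally, an element that centralizes a finite-index subgroup of $\Gamma$ preserves every loop splitting, by the last assertion of Proposition~\ref{prop:satisfied}, and so is trivial. This gives the uniqueness of $g$ and the injectivity of the natural maps. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
If $D$ is small, so are its nontrivial powers, and Theorem~\ref{theo:main} applies. Assume that $D$ is not small. A twist of a decomposition $A\ast A'$ with twistor in $A$ preserves $A\ast A''$, up to conjugacy, for every free factor $A''$ of $A'$. So it is small when $A'$ is nonabelian. Hence $D$ is $t\mapsto zt$ or $t\mapsto ztz^{-1}$ for some decomposition $F_N=A\ast\langle t\rangle$ and some $z\in A$. If $z$ lay in a corank one free factor $B$ of $A$, then $D$ would preserve both $A$ and $B\ast\langle t\rangle$. So $z$ is nonsimple in $A$.

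Write $z=w^k$ with $k\ge1$ and $w$ not a proper power. Let $S$ be the loop splitting with vertex group $A$, and let $R_S$ be the normal closure of $D^n$ in the stabilizer of $S$. The groups $R_{gS}:=gR_Sg^{-1}$ are well defined, and they generate the normal closure $\Gamma$ of $D^n$ in $\Out(F_N)$. By \eqref{eq:conj}, the group $R_S$ lies in the group $K_{kn}\times K_{kn}$ of twists $t\mapsto utu'$ with $u,u'\in K_{kn}$.

Let $S'\neq S$, let $x\in\pi_S(S')$, and let $\gamma\in R_S$ be nontrivial. If $n\ge 42$, Proposition~\ref{prop:spin} gives
\[d_S(S',\gamma S')\ge d^S(x,\gamma x)\ge n/2-5.\]
By Lemma~\ref{lemma:axioms} and Theorem~\ref{theo:cmm}, for all large $n$ the group $\Gamma$ is a free product of copies of $R_S$, one for each $\Gamma$-orbit of loop splittings. There are several orbits, because $\Gamma$ acts trivially on homology modulo $n$.

Suppose that $D$ is $t\mapsto zt$. Then $R_S=K_{kn}\times K_{kn}$. The group $K_{kn}$ contains no nontrivial simple element of $A$, as the corresponding twist would fix a neighbour of $S$. It is thus a nontrivial normal subgroup of infinite index in $A$, and so is free of infinite rank. Each of its uncountably many automorphisms extends to $\Gamma$, by the identity on all other direct and free factors. As roots are unique in a free group, no two of these agree on a finite-index subgroup.

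Suppose that $D$ is $t\mapsto ztz^{-1}$. Then $\Gamma$ acts trivially on integral homology, so the free product has infinitely many factors. The group $R_S$ is nonabelian and has unique roots, so it has an inner automorphism that is nontrivial on every finite-index subgroup. Applying this automorphism on an arbitrary set of free factors, and the identity on the others, gives uncountably many distinct elements of $\Comm(\Gamma)$.

The two alternatives exclude each other, since $\Out(F_N)$ is countable.
\end{proof}

\end{document}
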